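\documentclass[12pt]{amsart}
\usepackage[left=3cm,top=2cm,right=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}

\newcommand{\Rbb}{{\mathbb R}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Inequalities between Dirichlet and Neumann eigenvalues on curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Friedlander proved that the Neumann and Dirichlet eigenvalues of a Euclidean domain satisfy $\mu_{k+1}\leq\lambda_k$ for all $k$. We show that this is a local property of every Riemannian manifold of dimension at least two: each point has a neighborhood in which the inequality holds for all domains and all $k$, even in the presence of smooth electric and magnetic potentials. On a simple manifold, such as a ball of any radius in a Cartan--Hadamard manifold, it holds beyond an index that does not depend on the domain. We also prove the Levine--Weinberger inequality $\mu_{k+n}\leq\lambda_k$ for all convex domains in the sphere $S^n$, where it is sharp in every dimension, and Friedlander's inequality for large explicit classes of non-convex domains in a hemisphere.
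\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\Omega$ be a relatively compact open subset of a smooth Riemannian manifold of dimension $n\geq2$. We write $\mu_1\leq\mu_2\leq\dots$ and $\lambda_1\leq\lambda_2\leq\dots$ for its Neumann and Dirichlet eigenvalues, repeated according to multiplicity. Two classical theorems compare these sequences in $\Rbb^n$. Friedlander \cite{fried} (see also Filonov \cite{filonov}) showed that
\begin{equation}\label{F}
\mu_{k+1}\leq\lambda_k
\end{equation}
for all domains and all $k$. Levine and Weinberger \cite{lw}, extending work of Payne \cite{payne}, showed that
\begin{equation}\label{LW}
\mu_{k+n}\leq\lambda_k
\end{equation}
for all convex domains and all $k$. At $k=1$ these are lower bounds for $N(\Omega)=\#\{j\mid\mu_j\leq\lambda_1\}$, a quantity studied by Cox--MacLachlan--Steeves \cite{cms} and, in $\Rbb^n$ and on collapsing manifolds, by Hatcher \cite{hatcher}. Recent Euclidean improvements include \cite{rohleder}, \cite{rohleder2}, \cite{tz}, \cite{fg} and \cite{filonov2}.

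Much less is known in curved spaces. Mazzeo \cite{mazzeo} proved \eqref{F} in symmetric spaces of noncompact type and pointed out that it fails on spherical caps larger than a hemisphere. It also holds on Carnot groups \cite{fhl} and on mean convex domains in spheres \cite{al}, \cite{hw}. There are related results for surfaces satisfying a curvature condition \cite{hmz}. These arguments need either symmetries or special hypotheses on the metric. Our main purpose is to show that on small scales \eqref{F} needs neither.

\begin{nota}
We assume no boundary regularity unless it is stated. The numbers $\mu_k$ and $\lambda_k$ are the min-max values of the energy on $H^1(\Omega)$ and $H^1_0(\Omega)$. For Lipschitz $\Omega$ they are the usual eigenvalues. Open sets are nonempty, and $|\cdot|$ denotes Riemannian volume.
\end{nota}

\subsection{General Riemannian manifolds}
In this subsection the Laplacian may be replaced by
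$$\Lc=-\Delta_A+V,\qquad \nabla_A=\nabla-iA,$$
where $A$ is a fixed smooth real $1$-form and $V$ is a fixed smooth real function. The energy is then $\int_\Omega(|\nabla_Au|^2+V|u|^2)$. To our knowledge the following two results are new already for $A=V=0$.

\begin{thm}\label{local}
Every point of a smooth Riemannian manifold of dimension $n\geq2$ has a neighborhood $B$ such that
$$\mu_{k+1}(\Omega)\leq\lambda_k(\Omega)$$
for every open set $\Omega\subseteq B$ and every $k\geq1$.
\end{thm}

The neighborhood depends on neither $k$ nor the shape of $\Omega$. This uniformity is not accessible by perturbing the Euclidean inequality, since the gap between consecutive high eigenvalues is far smaller than the effect of the curvature.

Theorem \ref{local} is a consequence of a global statement. A compact manifold $M$ with smooth boundary is \emph{simple} if its boundary is strictly convex and $\exp_x:\exp_x^{-1}(M)\to M$ is a diffeomorphism for every $x\in M$. Examples are small geodesic balls in any manifold, all geodesic balls in a Cartan--Hadamard manifold, and all spherical caps smaller than a hemisphere.

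\begin{thm}\label{simple}
Let $M$ be a simple manifold of dimension $n\geq2$, and let $K$ be a compact subset of its interior. There is a number $\lambda_*$ such that, for every open set $\Omega\subseteq K$ and every $k\geq 1$,
$$\lambda_k(\Omega)\geq\lambda_*\quad\Longrightarrow\quad\mu_{k+1}(\Omega)\leq\lambda_k(\Omega).$$
The last inequality is strict if $\Omega$ is Lipschitz. In particular, there are $k_0$ and $v_0>0$, independent of $\Omega$, such that \eqref{F} holds whenever $k\geq k_0$ or $|\Omega|\leq v_0$.
\end{thm}

For operators with variable coefficients in $\Rbb^n$, the earlier results on \eqref{F} that we know impose structural conditions on the coefficients or the energy; see \cite{fl}, \cite{rohleder3} and \cite{schmatzler}.

\begin{remk}
Theorem \ref{simple} needs some global hypothesis. Remove a ball of radius $\epsilon$ from a closed manifold $X$. As $\epsilon\to0$, both spectra of the complement converge to the spectrum of $X$ \cite{chavel}. So \eqref{F} fails, for small $\epsilon$, at any index where that spectrum has a gap, and there are infinitely many such indices. The assumption $n\geq2$ is also needed: first-order perturbation theory gives $\mu_2>\lambda_1$ for $-d^2/dx^2+x^2$ on $(-\epsilon,\epsilon)$ when $\epsilon$ is small.
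\end{remk}

\subsection{Convex domains in the sphere}
From here on in the introduction, $A=V=0$. We call $\Omega\subseteq S^n$ \emph{convex} if it is the intersection of $S^n$ with an open convex cone other than $\Rbb^{n+1}$. For smooth convex domains, Hsu and Wang \cite{hw} obtained an index shift of about $n/2$. We prove the full shift.

\begin{thm}\label{convex}
If $n\geq2$ and $\Omega\subseteq S^n$ is convex, then $\mu_{k+n}(\Omega)\leq\lambda_k(\Omega)$ for every $k\geq1$. In particular, $N(\Omega)\geq n+1$.
\end{thm}

\begin{remk}
On the hemisphere, $\mu_{n+1}=\lambda_1=n<\mu_{n+2}$. So Theorem \ref{convex} is sharp in every dimension, and the hemisphere minimizes $N$ among convex spherical domains. In $\Rbb^n$, by contrast, the shift $n$ is far from optimal when $n$ is large \cite{filonov2}.
\end{remk}

\subsection{Non-convex domains in the sphere}
On the sphere the constants in Theorem \ref{simple} can be made explicit. Let $\theta$ be the distance from the north pole.

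\begin{thm}\label{hemi}
Let $n\geq2$, and let $\Omega$ be an open subset of the hemisphere $\{\theta<\pi/2\}\subseteq S^n$. Then $\mu_{k+1}(\Omega)\leq\lambda_k(\Omega)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\Omega$ is star-shaped with respect to the north pole, and $k\geq1$ is arbitrary;
\item[(b)] for some integer $j\geq1$, we have $\tan^2\theta<n+2j$ on $\Omega$ and $k>\binom{n+j-2}{n}$.
\end{enumerate}
In particular, \eqref{F} holds for every $k$ on every open subset of a cap of radius $\arctan\sqrt{n+2}$.
\end{thm}

The radius $\pi/2$ in (a) is optimal, because larger caps violate \eqref{F}.

We leave three problems open. We do not prove \eqref{F} for \emph{all} domains in a hemisphere. We do not know whether $k_0=1$ in Theorem \ref{simple} for the Laplacian of a Cartan--Hadamard manifold. Nor do we settle the conjecture that \eqref{LW} holds for non-convex Euclidean domains.

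\subsection{Outlines of proofs}
All four theorems use the principle behind \cite{fried} and \cite{filonov}: a $j$-dimensional space of solutions of $\Lc u=\lambda u$ on which the form of $\Lc-\lambda$ is negative gives an index shift of $j$. Friedlander's solutions are plane waves. Frank and Laptev \cite{fl} (see also \cite{fhl}) use instead a family of solutions whose squared moduli add up to a constant. It is enough for the sum to be \emph{superharmonic}, and strict superharmonicity survives small errors.

For Theorem \ref{simple} we take geometric optics solutions issuing from the points of $\partial M$. To leading order, the sum of their squared moduli lies in the range of the adjoint of the geodesic ray transform. A theorem of Pestov and Uhlmann \cite{pu} lets us make it strictly superharmonic. The pairing of geometric optics with the ray transform comes from the theory of inverse problems; see for example \cite{mss}. For Theorem \ref{hemi} we obtain an explicit sum by truncating Gegenbauer's addition formula.

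For Theorem \ref{convex} we differentiate a Dirichlet eigenfunction along Killing fields, as in \cite{lw}, \cite{al} and \cite{hw}. On the sphere this produces an extra boundary term of indefinite sign. The new point is that this term is governed by a symmetric matrix preserving the cone over $\Omega$. A Perron--Frobenius argument then selects an $n$-dimensional space of Killing fields on which it has the right sign.

\section{Solutions of negative energy}\label{prelim}

For $\lambda\in\Rbb$ and $u\in H^1(\Omega)$, put
$$Q_\lambda[u]=\int_\Omega\big(|\nabla_Au|^2+(V-\lambda)|u|^2\big).$$
The following lemma is the variational argument of \cite{filonov}.

\begin{lem}\label{shift}
Let $U\subseteq H^1(\Omega)$ be a $j$-dimensional space of solutions of $\Lc u=\lambda u$, and suppose that $Q_\lambda[u]<0$ for all nonzero $u\in U$. If $\lambda_k\leq\lambda$, then $\mu_{k+j}\leq\lambda$. The inequality is strict if $\Omega$ is Lipschitz and $\overline\Omega$ is a proper subset of a connected ambient manifold.
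\end{lem}

\begin{proof}
Let $E$ be the span of the first $k$ Dirichlet eigenfunctions, so that $Q_\lambda\leq0$ on $E$. Solutions are $Q_\lambda$-orthogonal to $H^1_0(\Omega)$. Hence $U\cap E=\{0\}$, and
$$Q_\lambda[u+v]=Q_\lambda[u]+Q_\lambda[v]\leq0\qquad(u\in U,\ v\in E).$$
The min-max principle gives $\mu_{k+j}\leq\lambda$.

Suppose that $\Omega$ is Lipschitz and $\mu_{k+j}=\lambda$. Some nonzero $z\in U\oplus E$ is orthogonal to all Neumann eigenfunctions with eigenvalue below $\lambda$. Since $Q_\lambda[z]\leq0$, it is a Neumann eigenfunction and $Q_\lambda[z]=0$. This forces $z\in E$. The extension of $z$ by zero then solves $\Lc z=\lambda z$ on the ambient manifold and vanishes on an open set, contradicting unique continuation.
\end{proof}

If $\Lc u=\lambda u$, then $\frac12\Delta|u|^2=|\nabla_Au|^2+(V-\lambda)|u|^2$ pointwise. So every solution that is smooth near $\overline\Omega$ satisfies
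\begin{equation}\label{key}
Q_\lambda[u]=\frac12\int_\Omega\Delta|u|^2 .
\end{equation}

\section{Proofs of Theorems \ref{local} and \ref{simple}}\label{general}

Let $M$ and $K$ be as in Theorem \ref{simple}, and write $M^\circ$ for the interior of $M$. Fix an open set $D$ with $K\subseteq D$ and $\overline D\subseteq M^\circ$. For $p\in\partial M$, let $r_p(x)=d(p,x)$.

We use the following standard properties of simple manifolds \cite{psu}. Every geodesic leaves $M$ in finite time. The function $r_p(x)$ is smooth on $\partial M\times M^\circ$, and $|\nabla r_p|=1$. For each $x\in M^\circ$, the map $p\mapsto\nabla r_p(x)$ is a diffeomorphism from $\partial M$ onto the unit sphere $S_xM$.

We also use the surjectivity of the adjoint ray transform.

\begin{thm}[Pestov--Uhlmann \cite{pu}; see also Chapter 8 of \cite{psu}]\label{PU}
Let $M$ be a simple manifold of dimension $n\geq2$, and let $f\in C^\infty(M)$ be real. There is a real function $F\in C^\infty(SM)$, invariant under the geodesic flow, such that $\int_{S_xM}F(x,v)\,dv=f(x)$ for all $x\in M$.
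\end{thm}

Our first step is to choose the intensities of the waves.

\begin{prop}\label{intensity}
There is a positive smooth function $\sigma_p(x)$ on $\partial M\times M^\circ$ such that
$$\dv(\sigma_p\nabla r_p)=0\quad\text{for each }p,\qquad\int_{\partial M}\Delta\sigma_p(x)\,dp=-1\quad\text{for each }x.$$
\end{prop}

\begin{proof}
Choose $f\in C^\infty(M)$ with $\Delta f=-1$, and let $F$ be given by Theorem \ref{PU}. Adding a constant to $F$ changes $f$ by a constant, so we may assume that $F>0$.

Let $J_p(x)>0$ be the Jacobian of $p\mapsto\nabla r_p(x)$, and use $(x,p)$ as coordinates on the unit sphere bundle of $M^\circ$. In these coordinates the Liouville measure is $J_p(x)\,dx\,dp$. The geodesic flow fixes $p$ and moves $x$ along $\nabla r_p$. Invariance of the Liouville measure therefore says that $\dv(J_p\nabla r_p)=0$. Put
$$\sigma_p(x)=F\big(x,\nabla r_p(x)\big)\,J_p(x).$$
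The first factor is constant along the integral curves of $\nabla r_p$, so $\dv(\sigma_p\nabla r_p)=0$. A change of variables gives $\int_{\partial M}\sigma_p(x)\,dp=f(x)$, and we apply $\Delta$ to this identity.
\end{proof}

To turn approximate solutions into exact ones, we need a well-known consequence of the absence of trapped geodesics. We include the short proof.

\begin{lem}\label{solve}
There is $\tau_0\geq1$ such that, for $\tau\geq\tau_0$ and $g\in L^2(D)$, the equation $(\Lc-\tau^2)v=g$ has a solution in $D$ with $\|v\|_{L^2(D)}\leq\|g\|_{L^2(D)}$.
\end{lem}

\begin{proof}
By the Hahn--Banach theorem, it suffices to prove that for large $\tau$,
$$\|\psi\|_{L^2}\leq\|(\Lc-\tau^2)\psi\|_{L^2}\qquad\text{for all }\psi\in C_c^\infty(D).$$
If this fails, there are $h_i\to0$ and $L^2$-normalized $\psi_i\in C_c^\infty(D)$ with $\|(h_i^2\Lc-1)\psi_i\|_{L^2}\leq h_i^2$. Embed $M$ in a closed manifold and extend the metric, $A$ and $V$ smoothly.

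The operator $h^2\Lc-1$ is symmetric, has semiclassical principal symbol $|\xi|^2-1$, and is $o(h)$ on our sequence. Hence a subsequence has a semiclassical defect measure which is a probability measure on the unit cosphere bundle, invariant under the geodesic flow \cite[Appendix E.3]{dz}. This measure is supported over $\overline D$. So some geodesic stays in $\overline D$ for all time, which is impossible.
\end{proof}

\begin{prop}\label{waves}
There is a constant $C$ such that, for all $p\in\partial M$ and $\tau\geq\tau_0$, the equation $\Lc u=\tau^2u$ has a smooth solution $u_{p,\tau}$ in $D$ with
$$\sup_K\big|\Delta|u_{p,\tau}|^2-\Delta\sigma_p\big|\leq\frac{C}{\tau}.$$
\end{prop}

\begin{proof}
Write $r=r_p$, and define the transport operator
$$\mathcal Ta=2\langle\nabla r,\nabla_Aa\rangle+(\Delta r)a .$$
Since $|\nabla r|=1$, we have
\begin{equation}\label{conj}
(\Lc-\tau^2)(e^{i\tau r}a)=e^{i\tau r}(\Lc a-i\tau\mathcal Ta).
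\end{equation}
Let $\delta=\frac12d(\overline D,\partial M)$. Each point of $\{x\in M^\circ\mid r(x)\geq\delta\}$ is joined within this set to $\{r=\delta\}$ by an integral curve of $\nabla r$. Solving linear ordinary differential equations along these curves, we define $a_0,a_1,\dots$ by
\begin{align*}
\mathcal Ta_0&=0, & a_0&=\sqrt{\sigma_p}\ \text{ on }\{r=\delta\},\\
i\mathcal Ta_{l+1}&=\Lc a_l, & a_{l+1}&=0\ \text{ on }\{r=\delta\}.
\end{align*}
These functions are smooth in $(p,x)$. So each of their derivatives is bounded on $\overline D$, uniformly in $p$. Since $A$ is real,
$$\dv(|a_0|^2\nabla r)=\operatorname{Re}(\overline{a_0}\,\mathcal Ta_0)=0 .$$
Thus $|a_0|^2$ and $\sigma_p$ solve the same transport equation with the same initial values, and $|a_0|^2=\sigma_p$.

Fix an integer $m$ with $2m>n/2+2$, and put
$$w=e^{i\tau r}\sum_{l=0}^{4m+3}\tau^{-l}a_l,\qquad g=(\Lc-\tau^2)w .$$
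By \eqref{conj}, $g=\tau^{-4m-3}e^{i\tau r}\Lc a_{4m+3}$, so $\|g\|_{H^{2m}(D)}\leq C\tau^{-2m-3}$. Let $v$ be the solution of $(\Lc-\tau^2)v=g$ given by Lemma \ref{solve}. Apply the interior elliptic estimate $m$ times to $\Lc v=\tau^2v+g$, on nested neighborhoods of $K$, and then use the Sobolev embedding. This gives
$$\|v\|_{C^2(K)}\leq C\tau^{2m}\big(\|v\|_{L^2(D)}+\|g\|_{H^{2m}(D)}\big)\leq C\tau^{-3}.$$

The function $u_{p,\tau}=w-v$ is an exact solution. Since $\|w\|_{C^2(K)}\leq C\tau^2$, we have $|u_{p,\tau}|^2=|w|^2+O(\tau^{-1})$ in $C^2(K)$. The oscillating factor cancels in $|w|^2$, so $|w|^2=|a_0|^2+O(\tau^{-1})$ in $C^2(K)$ as well. All constants are independent of $p$ and $\tau$.
\end{proof}

It is essential that the error in Proposition \ref{waves} is pointwise. This is what makes the threshold independent of $\Omega$, however small or irregular $\Omega$ may be.

\begin{proof}[Proof of Theorem \ref{simple}]
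Let $\Omega\subseteq K$ be open. By Proposition \ref{intensity},
$$\int_{\partial M}\int_\Omega\Delta\sigma_p\,dx\,dp=-|\Omega| .$$
So there is $p\in\partial M$ with $\int_\Omega\Delta\sigma_p\leq-|\Omega|/|\partial M|$. For this $p$, identity \eqref{key} and Proposition \ref{waves} give
$$Q_{\tau^2}[u_{p,\tau}]\leq\frac{|\Omega|}{2}\Big(\frac C\tau-\frac1{|\partial M|}\Big).$$
The right side is negative for $\tau\geq\tau_*:=\max\{\tau_0,2C|\partial M|\}$. Put $\lambda_*=\tau_*^2$. If $\lambda_k(\Omega)\geq\lambda_*$, Lemma \ref{shift} with $j=1$ and $\lambda=\tau^2=\lambda_k(\Omega)$ gives the inequality and its strict form.

For the last assertion, domain monotonicity gives $\lambda_k(\Omega)\geq\lambda_k(M^\circ)$, which tends to infinity with $k$. The Sobolev inequality on $M$ and the boundedness of $A$ and $V$ give $\lambda_1(\Omega)\geq c|\Omega|^{-2/n}-C'$, with $c>0$ and $C'$ independent of $\Omega$.
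\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
A sufficiently small closed geodesic ball $M$ about the given point is simple. Apply Theorem \ref{simple} with $K$ the concentric closed ball of half the radius. Any concentric open ball $B\subseteq K$ with $|B|\leq v_0$ has the required property.
\end{proof}

\section{Convex domains in the sphere}\label{convexsection}

In the rest of the paper, $A=V=0$. We first prove Theorem \ref{convex} under the following additional assumptions: $\Omega$ is smooth, $\overline\Omega$ lies in an open hemisphere, and the second fundamental form of $\partial\Omega$ is positive definite.

\begin{nota}
Let $\nu(x)\in\Rbb^{n+1}$ be the outward unit normal to $\partial\Omega$ in $S^n$. We set $\II(T,T)=\langle\nabla_T\nu,T\rangle$ and $H=\tr\II$. Let $\phi$ be a real Dirichlet eigenfunction with eigenvalue $\lambda=\lambda_k$, and put $h=\partial_\nu\phi$. By unique continuation, $h\not\equiv0$. Define the $(n+1)\times(n+1)$ matrix
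$$P=-\int_{\partial\Omega}h^2\,x\,\nu^{\mathsf T}.$$
\end{nota}

A skew-symmetric matrix $S$ defines the Killing field $X(x)=Sx$ on $S^n$. The function $X\phi$ is smooth on $\overline\Omega$ and solves $-\Delta u=\lambda u$. On $\partial\Omega$ we write $X=a\nu+T$ with $T$ tangent to the boundary, so that $X\phi=ah$ there.

\begin{lem}\label{killing}
The matrix $P$ is symmetric, and for every skew-symmetric $S$,
\begin{equation}\label{killingform}
Q_\lambda[X\phi]=-\frac12\int_{\partial\Omega}h^2\big(Ha^2+\II(T,T)\big)-\frac12\tr(S^{\mathsf T}SP).
\end{equation}
\end{lem}

\begin{proof}
Green's identity for $\phi$ and $X\phi$ gives $0=\int_{\partial\Omega}ah^2=-\tr(SP)$. This holds for all skew-symmetric $S$, so $P$ is symmetric.

On $\partial\Omega$ we have $\nabla\phi=h\nu$ and $\Delta\phi=0$. Hence $\nabla^2\phi(\nu,\nu)=-Hh$ and $\nabla^2\phi(\nu,T)=Th$. Since $\langle\nabla_\nu X,\nu\rangle=0$, it follows that $\partial_\nu(X\phi)=-Hah+Th$. Therefore
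$$Q_\lambda[X\phi]=\int_{\partial\Omega}ah\,(-Hah+Th)=-\int_{\partial\Omega}h^2\Big(Ha^2+\frac12\dv_{\partial\Omega}(aT)\Big).$$
The tangential divergence of a Killing field vanishes, so $\dv_{\partial\Omega}T=-Ha$. Differentiating $a=\langle Sx,\nu\rangle$ and substituting $T=Sx-a\nu$, we get
$$Ta=\langle ST,\nu\rangle+\II(T,T)=-\langle Sx,S\nu\rangle+\II(T,T).$$
Thus $\dv_{\partial\Omega}(aT)=\II(T,T)-\langle Sx,S\nu\rangle-Ha^2$. Finally, $\int_{\partial\Omega}h^2\langle Sx,S\nu\rangle=-\tr(S^{\mathsf T}SP)$, which gives \eqref{killingform}.
\end{proof}

Convexity makes the integral in \eqref{killingform} nonnegative. It also controls the trace, through the Perron--Frobenius argument for cones (compare \cite{birkhoff}).

\begin{lem}\label{perron}
The operator norm $\|P\|$ is an eigenvalue of $P$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the closed cone over $\overline\Omega$. It is convex, has nonempty interior and contains no line. For $x\in\partial\Omega$, the hyperplane $\nu(x)^\perp$ supports $\mathcal C$, so $\langle\nu(x),v\rangle\leq0$ for all $v\in\mathcal C$. Hence
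$$Pv=\int_{\partial\Omega}h^2\,\langle-\nu,v\rangle\,x\ \in\ \mathcal C\qquad\text{for all }v\in\mathcal C .$$

Suppose that $\|P\|$ is not an eigenvalue. Then $P\neq0$, and $-\|P\|$ is the only eigenvalue of maximal modulus. Choose $v\in\mathcal C$ whose projection $z$ onto the corresponding eigenspace is nonzero. The vectors $(P/\|P\|)^lv$ lie in $\mathcal C$. They converge to $z$ along even $l$ and to $-z$ along odd $l$. So $\mathcal C$ contains a line, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}, Part 1]
Assume that $\Omega$ is as above. Let $e$ be a unit vector with $Pe=\|P\|e$. For $b\in e^\perp$, let $S_b=be^{\mathsf T}-eb^{\mathsf T}$, and let $X_b$ be the associated Killing field. Then $S_b^{\mathsf T}S_b=|b|^2ee^{\mathsf T}+bb^{\mathsf T}$, so
$$\tr(S_b^{\mathsf T}S_bP)=\|P\|\,|b|^2+\langle Pb,b\rangle\geq0 .$$
If $b\neq0$, the field $X_b$ vanishes only on a great sphere of dimension $n-2$. Meanwhile $h\neq0$ on a relatively open subset of $\partial\Omega$. Since $\II$ is positive definite, \eqref{killingform} gives $Q_\lambda[X_b\phi]<0$.

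The functions $X_b\phi$ therefore span an $n$-dimensional space of solutions on which $Q_\lambda$ is negative definite. By Lemma \ref{shift}, $\mu_{k+n}<\lambda_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}, Part 2]
Now let $\Omega$ be any convex domain. It lies in an open hemisphere, and gnomonic projection maps it to an open convex subset of $\Rbb^n$. Exhaust this set by smooth bounded convex domains with positive definite second fundamental form. This positivity is projectively invariant, so we obtain an increasing exhaustion $\Omega_i$ of $\Omega$ by domains covered by Part 1. Since $C_c^\infty(\Omega)$ is dense in $H_0^1(\Omega)$, we have $\lambda_k(\Omega_i)\to\lambda_k(\Omega)$.

The $\Omega_i$ are convex and contain a common ball, so they satisfy a uniform interior cone condition. Hence there are $q>2$ and $C$, independent of $i$, such that $\|u\|_{L^q(\Omega_i)}\leq C\|u\|_{H^1(\Omega_i)}$.

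Take the first $k+n$ orthonormal Neumann eigenfunctions of $\Omega_i$. By Part 1 their $H^1$ norms are bounded. Along a subsequence they converge, weakly in $H^1$ and strongly in $L^2$, on each $\Omega_{i_0}$. The $L^q$ bound and $|\Omega\setminus\Omega_{i_0}|\to0$ show that no mass is lost at the boundary. So the limits are orthonormal in $L^2(\Omega)$. By lower semicontinuity of the energy, they lie in $H^1(\Omega)$, and the Rayleigh quotient on their span is at most $\lim_i\lambda_k(\Omega_i)=\lambda_k(\Omega)$. The min-max principle completes the proof.
\end{proof}

\section{Non-convex domains in the sphere}\label{hemisection}

Write $\lambda=s(s+n-1)$, where $s>0$ is not an integer, and put $L=\lfloor s\rfloor$. Theorem \ref{hemi} rests on the following exact counterpart of Propositions \ref{intensity} and \ref{waves}.

\begin{prop}\label{sos}
There are finitely many smooth solutions $u_i$ of $-\Delta u=\lambda u$ on $\{\theta<\pi\}$ such that $\rho=\sum_i|u_i|^2$ depends only on $\theta$ and satisfies
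\begin{enumerate}
\item[(i)] $\rho'(\theta)<0$ for $0<\theta\leq\pi/2$;
\item[(ii)] $\Delta\rho<0$ for $0<\theta\leq\arctan\sqrt{n+2L}$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\ell\geq0$, put
$$\kappa_\ell=\lambda-\ell(\ell+n-1),\qquad b_\ell=\frac{\kappa_\ell}{n+2\ell}.$$
Then $\kappa_{\ell+1}=\kappa_\ell-(n+2\ell)$, and no $\kappa_\ell$ vanishes. Moreover $\kappa_\ell>0$ for $\ell\leq L$, and $\kappa_{L+1}<0$. In particular, $0<b_L<1$.

Let $G_\ell$ be the solution on $(-1,1]$ of
\begin{equation}\label{geg}
(1-t^2)G''-(n+2\ell)\,tG'+\kappa_\ell G=0
\end{equation}
that is analytic at $t=1$ and has $G_\ell(1)=1$. Put $f_\ell(\theta)=\sin^\ell\theta\;G_\ell(\cos\theta)$. For each spherical harmonic $Y$ of degree $\ell$ on $S^{n-1}$, the product $f_\ell Y$ is a smooth solution of $-\Delta u=\lambda u$ on $\{\theta<\pi\}$. The squares of an orthonormal basis of such harmonics add up to a constant. So every sum $\sum_{\ell\leq L}c_\ell f_\ell^2$ with $c_\ell>0$ has the form $\sum_i|u_i|^2$.

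Differentiating \eqref{geg} shows that $G_\ell'=b_\ell G_{\ell+1}$. Substituting this back into \eqref{geg} gives
\begin{equation}\label{lower}
(n+2\ell)(G_\ell-tG_{\ell+1})=-(1-t^2)G_{\ell+1}' .
\end{equation}
In terms of $f_\ell$, these two relations read
\begin{equation}\label{ladder}
\begin{aligned}
f_\ell'&=\ell\cot\theta\,f_\ell-b_\ell f_{\ell+1},\\
f_{\ell+1}'&=-(\ell+n-1)\cot\theta\,f_{\ell+1}+(n+2\ell)f_\ell .
\end{aligned}
\end{equation}
Eliminating the cotangent between the two expressions for $f_\ell'$, we get
$$f_\ell'=\ell f_{\ell-1}-\beta_\ell f_{\ell+1},\qquad\text{where}\quad\beta_0=b_0,\quad\beta_\ell=\frac{\ell+n-2}{2\ell+n-2}\,b_\ell\quad(\ell\geq1).$$
For $\ell=0$ the first term is absent. Note that $\beta_0,\dots,\beta_L>0$.

Define $c_0=1$ and $c_{\ell+1}=\beta_\ell c_\ell/(\ell+1)$, and let $\rho=\sum_{\ell=0}^Lc_\ell f_\ell^2$. The derivative telescopes:
\begin{equation}\label{rhoprime}
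\rho'=-2c_L\beta_L\,f_Lf_{L+1}.
\end{equation}
Using \eqref{ladder} once more, we find
\begin{equation}\label{laprho}
\Delta\rho=\rho''+(n-1)\cot\theta\,\rho'=-2c_L\beta_L\big((n+2L)f_L^2-b_Lf_{L+1}^2\big).
\end{equation}

It remains to determine the signs. The function $y(\theta)=G_{L+1}(\cos\theta)$ satisfies
$$\big(\sin^{n+2L+1}\theta\;y'\big)'=-\kappa_{L+1}\sin^{n+2L+1}\theta\;y,\qquad y(0)=1 .$$
Since $\kappa_{L+1}<0$, we have $y>0$ and $y'>0$ on $(0,\pi)$. Thus $G_{L+1}>0$ and $G_{L+1}'<0$ on $(-1,1)$. By \eqref{lower}, $G_L>tG_{L+1}\geq0$ for $0\leq t<1$.

So $f_L$ and $f_{L+1}$ are positive on $(0,\pi/2]$, and (i) follows from \eqref{rhoprime}. We also obtain $f_{L+1}<\tan\theta\,f_L$ on $(0,\pi/2)$. Since $b_L<1$, (ii) follows from \eqref{laprho}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hemi}]
Take $\lambda=s(s+n-1)>\lambda_k(\Omega)$ with $s>0$ not an integer, and let $\rho$ be as in Proposition \ref{sos}. We claim that $\int_\Omega\Delta\rho<0$.

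In case (a), $\Omega$ is given in polar coordinates by $\theta<R(\omega)$, where $\omega\in S^{n-1}$ and $0<R\leq\pi/2$. By (i),
$$\int_\Omega\Delta\rho=\int_{S^{n-1}}\rho'(R(\omega))\,\sin^{n-1}R(\omega)\,d\omega<0 .$$

In case (b), recall that the Dirichlet eigenvalues of the hemisphere are $i(i+n-1)$ for $i\geq1$, with multiplicities $\binom{n+i-2}{n-1}$. Exactly $\binom{n+j-2}{n}$ of them lie below $j(j+n-1)$. By domain monotonicity, $\lambda_k(\Omega)\geq j(j+n-1)$, so $L\geq j$. Then (ii) gives $\Delta\rho<0$ almost everywhere on $\Omega$. This proves the claim.

By \eqref{key}, $\sum_iQ_\lambda[u_i]=\frac12\int_\Omega\Delta\rho<0$, so some $u_i$ has $Q_\lambda[u_i]<0$. Lemma \ref{shift} gives $\mu_{k+1}(\Omega)\leq\lambda$, and we let $\lambda$ decrease to $\lambda_k(\Omega)$. The last assertion of the theorem is case (b) with $j=1$.
\end{proof}

\end{document}
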